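\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[left=2cm,right=2cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[title]{appendix}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\textbf{\roman*})}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{{\rm d}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\st}{\xrightarrow{\rm st}}

\begin{document}
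\title{Central limit theorem for the heat trace of Liouville quantum gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider Liouville quantum gravity with parameter $\gamma\in(0,2)$, built from the zero-boundary Gaussian free field on a bounded simply connected Lipschitz domain $D$. Let $\mu$ be its area measure and $H(t)$ its heat trace. Berestycki and Wong \cite{BW} proved the Weyl law $tH(t)\to c_\gamma\mu(D)$ and raised the problem of second-order spectral asymptotics. We show that $\sqrt t\,(H(t)-c_\gamma\mu(D)/t)$ converges stably to a centred normal law with variance $\sigma_\gamma^2\mu(D)$, where $\sigma_\gamma>0$ depends only on $\gamma$. As an application, the analogue of P\'olya's inequality fails almost surely. The proof carries the martingale decomposition of Berzunza Ojeda and Connor \cite{BC} from the generations of a branching process to the scales of the free field.
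\end{abstract}

\noindent{\sc Key words and phrases}: Brownian loop measure, central limit theorem, heat trace, Liouville quantum gravity, P\'olya's conjecture, Weyl's law.

\noindent{\sc MSC 2020 Subject Classifications}: 60G60; 60F05; 35P20; 60J65.

\section{Introduction}

Liouville quantum gravity on a planar domain $D$ is the random geometry whose area measure is formally $\mu(\dd x)=e^{\gamma h(x)}\dd x$, where $h$ is a Gaussian free field and $\gamma\in(0,2)$; see \cite{DS}. Its natural diffusion is Liouville Brownian motion, the time change of planar Brownian motion by $\mu$, which was constructed by Garban, Rhodes and Vargas \cite{GRV} and by Berestycki \cite{Ber15}. When the diffusion is killed on $\partial D$, it has discrete spectrum $0<\lambda_1\le\lambda_2\le\cdots$; see \cite{AK,BW}. We are interested in the counting function and the heat trace,
\[
N(\lambda)\coloneqq\#\{j:\lambda_j\le\lambda\}\qquad\text{and}\qquad H(t)\coloneqq\sum_{j\ge1}e^{-\lambda_jt}.
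\]

Rhodes and Vargas \cite{RV} showed that the spectral dimension equals two. Berestycki and Wong \cite{BW} then proved Weyl's law: both $N(\lambda)/\lambda$, as $\lambda\to\infty$, and $tH(t)$, as $t\to0$, converge in probability to $c_\gamma\mu(D)$, where
\begin{equation}\label{cgamma}
c_\gamma\coloneqq\frac1{\pi\beta},\qquad\beta\coloneqq2-\frac{\gamma^2}2.
\end{equation}
They asked for the order of the next term, and whether it is a boundary correction, as for Euclidean domains, or a random fluctuation. Their simulations also led them to propose the inequality $N(\lambda)\le c_\gamma\mu(D)\lambda$, in analogy with P\'olya's conjecture \cite{Polya}. A survey of the subject is given in \cite{Ber25}. More recently, Berestycki and Klein \cite{BK} studied the expansion of the heat trace in connection with KPZ scaling. As far as we know, neither the size nor the law of its random fluctuations has been determined.

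In this paper, we find the second-order term of the heat trace for every $\gamma\in(0,2)$. Theorem~\ref{main} shows that it has exact order $t^{-1/2}$, and that it is asymptotically centred and Gaussian with variance proportional to the area. The boundary does not contribute at this order. It follows that $(N(\lambda)-c_\gamma\mu(D)\lambda)/\sqrt\lambda$ is almost surely unbounded both above and below, which disproves the P\'olya-type inequality.

The method comes from Crump-Mode-Jagers branching processes counted with a random characteristic. Their law of large numbers is due to Nerman \cite{Nerman}. Charmoy, Croydon and Hambly \cite{CCH} used them to prove central limit theorems for the spectra of random fractals that split into independent copies of themselves. Iksanov, Kolesko and Meiners \cite{IKM} obtained a general central limit theorem for independent characteristics. Berzunza Ojeda and Connor \cite{BC} allowed a characteristic to depend on several generations. Their idea is to expand it into increments of conditional expectations, one for each generation, and to regroup the increments according to the randomness that reveals them. This produces a new characteristic $\chi$ whose copies are martingale differences, and the quadratic variation is found by applying Nerman's theorem to $\chi^2$. A Liouville surface does not split into independent pieces, so none of these theorems applies to it. We show that the idea of \cite{BC} does. \\

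Section~\ref{model} introduces the model and writes smoothed heat traces as integrals over Brownian loops. The main result is stated in Section~\ref{results} and applied to P\'olya's inequality in Section~\ref{application}. Section~\ref{aux} contains the estimates on conditional expectations and a law of large numbers. In Section~\ref{smooth} we prove the central limit theorem for smoothed traces, and in Section~\ref{proofmain} we remove the smoothing and show that the variance is positive. The appendices contain the proofs of the preliminary results of Section~\ref{model}.

\paragraph{Notation.} We write $B(y,r)$ for a closed disc, $B_K\coloneqq B(0,K)$, and $\mathcal Q_s$ for the partition of $\R^2$ into grid squares of side $s$. For a signed measure $\nu$, $|\nu|$ is its total variation measure and $\nu(\psi)\coloneqq\int\psi\,\dd\nu$. The norm of $L^p(\mathbb P)$ is $\|\cdot\|_p$. The symbol $\st$ denotes stable convergence, that is, convergence in distribution jointly with every fixed random variable. The positive constants $C$ and $\varepsilon$ may change from line to line. They may depend on $\gamma$, $D$, fixed auxiliary parameters, and a compact subset of $(0,\infty)$ containing the supports of the test functions, but never on $\lambda$.

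\section{The Liouville measure and loop characteristics}\label{model}

Let $D\subset\R^2$ be a bounded simply connected domain. Write $d(x)\coloneqq{\rm dist}(x,\partial D)$, and let $R(x)$ be the conformal radius, so that $d\le R\le4d$. Let $\Delta_D$ be the Dirichlet Laplacian and $G_D$ the kernel of $2\pi(-\Delta_D)^{-1}$. The zero-boundary Gaussian free field $h$ has covariance $G_D$. Its {\sl Liouville measure} $\mu$ is the limit of $\delta^{\gamma^2/2}e^{\gamma h^{\rm circ}_\delta(x)}\dd x$ as $\delta\to0$, where $h^{\rm circ}_\delta$ is the circle average \cite{DS,Ber17}. Almost surely $0<\mu(D)<\infty$, and the Green operator $\mathbf G$ with kernel $G_D/\pi$ is Hilbert--Schmidt on $L^2(\mu)$. Its eigenvalues are the numbers $1/\lambda_j$, and we denote orthonormal eigenfunctions by $e_j$.

Dilating $D$ multiplies $\mu$ and the numbers $1/\lambda_j$ by the same constant, which does not affect our results. We therefore assume that ${\rm diam}(D)\le1$. Put
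\[
\xi(p)\coloneqq2p-\frac{\gamma^2}2p(p-1).
\]
Since $\xi(1/2)=1+\gamma^2/8>1$ and $\gamma<2$, we can fix
\begin{equation}\label{exponents}
\kappa\in(0,1/2)\ \text{ with }\ \xi(\kappa)>1,\qquad q\in(1,2)\ \text{ and }\ \vartheta\ \text{ with }\ q\gamma^2/2<\vartheta<2.
\end{equation}
Then $\xi(q)>2$ and $\varepsilon_0\coloneqq(q-1)(\vartheta-q\gamma^2/2)>0$. \\

We decompose $h$ into scales with finite range of dependence by means of the wave equation, following Bauerschmidt \cite{Bau}. Fix a smooth radial function $\phi\ge0$ supported in $B_1$, with $\phi(0)>0$ and $\int\phi^2=1$, and let $F(s)\coloneqq\int\cos(sx_1)\phi(x)\dd x$. Let $\phi_{y,r}(x)$ be the kernel of $r^2F(r\sqrt{-\Delta_D})$ at $(x,y)$. Let $W$ be a white noise on $D\times(0,\infty)$ with intensity
\[
\m(\dd y,\dd r)\coloneqq r^{-3}\dd y\,\dd r,
\]
and let $\F_r$ be generated by its restriction to $D\times(r,\infty)$. Thus $\F_r$ grows as $r$ decreases. Define
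\[
h_r(x)\coloneqq\int_{D\times(r,\infty)}\phi_{y,s}(x)W(\dd y,\dd s),\qquad
\mu_r(x)\coloneqq R(x)^{\gamma^2/2}\exp\Big(\gamma h_r(x)-\frac{\gamma^2}2\Var h_r(x)\Big).
\]
We also write $\mu_r$ for the measure $\mu_r(x)\dd x$. A point $(y,r)\in D\times(0,1]$ is called a {\sl cell}. For $K\ge1$, let $\W_K$ be the set of cells with $r\le d(y)/(10K)$, and let $\W_K^c$ be the set of all other cells.

We also use a stationary version $X_r$, $r\le1$, of this field. It is built from a white noise on $\R^2\times(0,1]$ and the kernels $\phi((x-y)/r)$. We set $\mu^X_r\coloneqq r^{\gamma^2/2}e^{\gamma X_r}$, and we mark objects derived from $X$ with a superscript $X$. The next two lemmas are proved in Appendix~\ref{appA}.

\begin{lemma}\label{field}
The fields $h_r$ converge as $r\to0$ to a zero-boundary Gaussian free field. Moreover:
\begin{enumerate}
\item $|\phi_{y,r}|\le C$, and $\phi_{y,r}$ vanishes outside $B(y,r)$. If $\max(d(x),d(y))>r$, then $\phi_{y,r}(x)=\phi((x-y)/r)$.
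\item There is a constant $a_0$ such that $\Var h_r(x)=\log(R(x)/r)-a_0$ for $r\le d(x)$. For all $x\in D$ and $s<r$,
\[
\Var h_r(x)\le\log_+(d(x)/r)+C,\qquad\Var(h_s(x)-h_r(x))\le\log(r/s)+C.
\]
\item For $(y,r)\in\W_K$, put $\eta_{y,r}(z)\coloneqq h_r(y+rz)-h_r(y)$, $z\in B_{2K}$. For every $p>0$,
\[
\E\exp\big(p\|\eta_{y,r}\|_{C^1}\big)\le C_{p,K},\qquad\big\|\Cov(\eta_{y,r}(\cdot),h_r(y))\big\|_{C^1}\le C_K.
\]
The same bounds hold for $X$, for all $y\in\R^2$ and $r\le1$.
\end{enumerate}
\end{lemma}

From now on $h=\lim h_r$. Taking conditional expectations in the circle-average approximation, which converges in $L^1$, gives $\E[\mu(\cdot)\mid\F_r]=\mu_r(\cdot)$. Hence $\mu_r\to\mu$ weakly, almost surely.

The {\sl Brownian loop measure} \cite{LW} is $\n\coloneqq\int_{\R^2}\dd x\int_0^\infty(2\pi u^2)^{-1}P^u_{x,x}\,\dd u$, where $P^u_{x,x}$ is the law of a Brownian bridge of duration $u$ from $x$ to $x$. It is invariant under translations and Brownian scaling. Its restriction to loops contained in $D$ is $\n_D$. For a loop $\omega$, let $x_\omega$ be its starting point, $\rho_\omega$ its diameter and $o_\omega$ its occupation measure. Let $M_\omega$ be the least number such that $o_\omega(Q)\le M_\omega\rho_\omega^2(s/\rho_\omega)^\vartheta$ for all squares $Q$ of side $s\le\rho_\omega$. In particular, $o_\omega(\R^2)\le M_\omega\rho_\omega^2$.

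\begin{lemma}\label{moments}
\begin{enumerate}
\item For measurable $\Psi\ge0$ and $0<s<s'$,
\begin{equation}\label{loops}
\int(1+M_\omega)^2\Psi(x_\omega,\rho_\omega)\,\n(\dd\omega)\le C\int\Psi\,\dd\m,\qquad
\int_{s<\rho_\omega\le s'}o_\omega(\dd x)\,\n(\dd\omega)=\frac{\log(s'/s)}\pi\,\dd x.
\end{equation}
\item Let $r\le1$, and let $o$ be a finite measure on $D$ with $o(Q)\le Mr^2(s/r)^\vartheta$ for all squares $Q$ of side $s\le r$. Let $\mathcal A\subseteq\F_r$ be a $\sigma$-algebra, and suppose that $\E[\mu_r(x)^q\mid\mathcal A]\le w^q$ on the support of $o$, with $w$ $\mathcal A$-measurable. Then every square $Q$ of side $s\le r$ satisfies
\begin{equation}\label{qmoment}
\E\Big[\sup_{s'\le r}\Big(\int_Q\mu_{s'}\,\dd o\Big)^q\,\Big|\,\mathcal A\Big]\le Cw^q(Mr^2)^{q-1}(s/r)^{\varepsilon_0}o(Q).
\end{equation}
The same holds for $X$.
\end{enumerate}
\end{lemma}

Thus, for $\n_D$-almost every $\omega$, the measures $\mu_r(x)o_\omega(\dd x)$ form a uniformly integrable martingale. We denote the limit by $\ell_\omega$ and its total mass by $L_\omega$. This mass is the duration of $\omega$ in Liouville time.

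A {\sl test function} is an element $g\in C_c^\infty(0,\infty)$. We put
\[
\hat g(y)\coloneqq\int_0^\infty g(t)e^{-ty}\dd t,\qquad I(g)\coloneqq\int_0^\infty g(t)\frac{\dd t}t=\int_0^\infty\hat g(y)\dd y,\qquad g^*(t)\coloneqq(tg(t))'.
\]
Note that $I(g^*)=I(g)$ and $\widehat{g^*}(y)=-y\hat g'(y)$. For $\lambda>0$, define the random signed measure
\begin{equation}\label{nu}
\nu^g(\dd x)=\nu^g_\lambda(\dd x)\coloneqq\int g(\lambda L_\omega)\,\lambda\ell_\omega(\dd x)\,\n_D(\dd\omega).
\end{equation}
Taking $r=\rho_\omega\le1$ and $\mathcal A$ trivial in \eqref{qmoment} gives
\begin{equation}\label{Lq}
\E L_\omega^q\le CM_\omega^q\rho_\omega^{\xi(q)},\qquad\E(L^X_\omega)^q\le CM_\omega^q\rho_\omega^{\xi(q)}.
\end{equation}
Since $l|g(l)|\le C\|g\|_\infty l^q$ and $\xi(q)>2$, \eqref{loops} shows that \eqref{nu} converges absolutely in $L^1(\mathbb P)$.

The following trace formula is a version of the bridge decomposition used in \cite{RV,BW}; see also \cite{LeJan,APPS}. It is proved in Appendix~\ref{appB}.

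\begin{proposition}\label{trace}
Almost surely, for all test functions $g$ and all $\lambda>0$,
\[
\nu^g(\dd x)=\sum_{j\ge1}\hat g(\lambda_j/\lambda)e_j(x)^2\mu(\dd x),\qquad\text{and so}\qquad\nu^g(D)=\int_0^\infty g(t)H(t/\lambda)\dd t.
\]
The same holds on any open disc with $w\mu^X$ and $w\ell^X_\omega$ in place of $\mu$ and $\ell_\omega$, for any bounded continuous $w\ge0$.
\end{proposition}

\section{The main results}\label{results}

\subsection{Assumptions on the surface}

The following assumptions are in force for the rest of the paper.
\begin{enumerate}[label=(\textbf{A.\arabic*})]
\item\label{A1} $\gamma\in(0,2)$, and $h$ is the zero-boundary Gaussian free field on $D$.
\item\label{A2} $D$ is a bounded simply connected Lipschitz domain.
\end{enumerate}
We use the Lipschitz condition only through its consequence that $\{x\in D\cap B(y,r):d(x)<s\}$ has area at most $Crs$, for all $y$, $r$ and $s$.

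\subsection{Main results}

For $\lambda>0$, define the rescaled remainder
\[
Y_\lambda(t)\coloneqq\lambda^{-1/2}\Big(H(t/\lambda)-c_\gamma\mu(D)\frac\lambda t\Big),\qquad t>0.
\]
We give $C(0,\infty)$ the topology of locally uniform convergence.

\begin{theorem}\label{main}
Suppose that \ref{A1}--\ref{A2} hold. There is a continuous centred Gaussian process $\mathcal G$ on $(0,\infty)$, independent of $h$ and with a law depending only on $\gamma$, such that
\[
Y_\lambda\st\sqrt{\mu(D)}\;\mathcal G\quad\text{in }C(0,\infty),\quad\text{as }\lambda\to\infty.
\]
Moreover, $\Var\mathcal G(t)=\sigma_\gamma^2/t$ with $\sigma_\gamma\in(0,\infty)$. As $t\to0$,
\begin{equation}\label{clt}
\sqrt t\,\Big(H(t)-\frac{c_\gamma\mu(D)}t\Big)\st\sigma_\gamma\sqrt{\mu(D)}\;\mathcal N
\qquad\text{and}\qquad
t\,\E\Big[\Big(H(t)-\frac{c_\gamma\mu(D)}t\Big)^2\Big]\to\sigma_\gamma^2\,\E\mu(D),
\end{equation}
where $\mathcal N$ is a standard normal variable independent of $h$.
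\end{theorem}

\begin{remark}
For $\gamma\ge\sqrt2$ the area $\mu(D)$ has infinite variance, yet the remainder in \eqref{clt} is square integrable. The proof does not use the first-order law of \cite{BW}, and it derives the constant \eqref{cgamma} in Lemma~\ref{small}.
\end{remark}

We now describe the proof and what it takes from \cite{BC}. Cells play the role of individuals, scales that of generations, and $\mu(D)$ that of the limit of Nerman's martingale. By \eqref{nu}, a smoothed trace is an integral over cells of the contribution of the loops with a given starting point and diameter. This contribution is not an individual characteristic, since it depends on the neighbouring cells and on all finer scales. As in \cite{BC}, we expand it into increments of conditional expectations and collect the increments revealed by the same cell. The resulting characteristic is
\begin{equation}\label{chi}
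\chi^g(y,r)\coloneqq\gamma\,\zeta^g_r(\phi_{y,r}),\qquad\text{where}\qquad\zeta^g_r\coloneqq\E[\nu^g\mid\F_r]-c_\gamma I(g)\lambda\mu_r.
\end{equation}
Here the conditional expectation is obtained by integrating out the noise at scales below $r$. Up to a negligible term, $\sqrt\lambda\int gY_\lambda$ is the stochastic integral of $\chi^{g^*}$. We find its quadratic variation from a law of large numbers of Nerman's type.

Three further arguments are needed. First, the conditional mean in a cell of large mass $A$ must agree with the Weyl term up to $o(\sqrt A)$. This replaces the expansion of the mean assumed in \cite{IKM,BC}, and it holds because $\xi(1/2)>1$. Second, the smoothing is removed by an interpolation, performed separately for cells of each mass. Third, the variance is positive because a surface attached by a very thin neck has an eigenvalue close to zero, however small its area is.

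For the unsmoothed function $N(\lambda)$ we obtain a lower bound on the remainder, given in the next section. We do not prove a matching upper bound or a limit law for it.

\section{Application to P\'olya's inequality}\label{application}

Put $N_0\coloneqq N$, and for $p>0$ let $N_p(\lambda)\coloneqq\sum_j(1-\lambda_j/\lambda)_+^p$ be the Riesz mean. For Euclidean domains, P\'olya's conjecture asserts that $N_0$ never exceeds its Weyl term, and the Berezin--Li--Yau inequality establishes this for $N_1$. Both statements fail in Liouville quantum gravity.

\begin{corollary}\label{polya}
Suppose that \ref{A1}--\ref{A2} hold, let $p\ge0$, and put $R_p(\lambda)\coloneqq N_p(\lambda)-c_\gamma\mu(D)\lambda/(p+1)$. Almost surely,
\[
\limsup_{\lambda\to\infty}\frac{R_p(\lambda)}{\sqrt\lambda}=+\infty\qquad\text{and}\qquad\liminf_{\lambda\to\infty}\frac{R_p(\lambda)}{\sqrt\lambda}=-\infty.
\]
In particular, $N(\lambda)>c_\gamma\mu(D)\lambda$ for arbitrarily large $\lambda$, almost surely.
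\end{corollary}

\begin{proof}
Since $\int_0^\infty(x-y)_+^pe^{-x}\dd x=\Gamma(p+1)e^{-y}$ for $y\ge0$,
\[
H(t)-\frac{c_\gamma\mu(D)}t=\frac1{\Gamma(p+1)}\int_0^\infty R_p(x/t)\,x^pe^{-x}\dd x.
\]
Let $\Omega_n$ be the event that $R_p(\lambda)\le n(1+\sqrt\lambda)$ for all $\lambda>0$. On $\Omega_n$ we have $\sqrt t\,(H(t)-c_\gamma\mu(D)/t)\le Cn$ for all $t\le1$. The stable convergence in \eqref{clt} then gives $\mathbb P(\Omega_n\cap\{\sigma_\gamma\sqrt{\mu(D)}\,\mathcal N>Cn\})=0$. As $\sigma_\gamma\sqrt{\mu(D)}>0$ and $\mathcal N$ is independent of $h$, it follows that $\mathbb P(\Omega_n)=0$. The upper limit is finite only on $\bigcup_n\Omega_n$. The same argument applies to $-R_p$.
\end{proof}

\section{Auxiliary results}\label{aux}

For $(y,r)\in\W_K$, the field seen from the cell is
\[
V_{y,r}(z)\coloneqq\log\big(\lambda r^2\mu_r(y+rz)\big),\qquad z\in B_{2K}.
\]
By Lemma~\ref{field}(ii), $\mu_r=(re^{a_0})^{\gamma^2/2}e^{\gamma h_r}$ on $B(y,2Kr)$, so $V_{y,r}=V_{y,r}(0)+\gamma\eta_{y,r}$. For $V\in C^1(B_{2K})$, and in particular for $V=V_{y,r}$, we write
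\[
A\coloneqq e^{V(0)}\qquad\text{and}\qquad\Lambda\coloneqq\sup_{B_{2K}}|\nabla V|.
\]
We call $A$ the {\sl mass} of the cell. For a random function $f$ on cells, we set $\|f\|_\m^2\coloneqq\E\int f^2\dd\m$.

\subsection{The expected number of cells of given mass}

Let $(S_u)_{u\ge0}$ be a Brownian motion started from $0$, with drift $-\beta$ and variance parameter $\gamma^2$. Let $\mathsf p_u$ be the density of $S_u$. We use the classical formulas
\begin{equation}\label{green}
\int_0^\infty\mathsf p_u(x)\dd u=\frac{e^{-2\beta x_+/\gamma^2}}\beta,\qquad
\int_0^\infty e^{-su}\mathsf p_u(-x)\dd u=\frac{\exp\big(-x(\sqrt{\beta^2+2\gamma^2s}-\beta)/\gamma^2\big)}{\sqrt{\beta^2+2\gamma^2s}},
\end{equation}
the first for $x\in\R$ and the second for $x,s\ge0$.

\begin{lemma}\label{count}
Let $K\ge1$ and $p\ge0$. For all Borel sets $B\subseteq D$, all $k\in\mathbb Z$ and all $\lambda>0$,
\[
\E\int_{\W_K}\one_{\{y\in B,\ k\le\log A<k+1\}}\,e^{p\Lambda}\,\dd\m\le C_{p,K}\,{\rm Leb}(B)\,\lambda e^{-k}.
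\]
\end{lemma}

\begin{proof}
On the event in question, $r^{-3}\le Ae^{-k}r^{-3}=\lambda e^{-k}\mu_r(y)/r$. Put $v\coloneqq\Var h_r(y)$. Then $v\ge\log10>1$ and $\dd v=-\dd r/r$. We use $\mu_r(y)/R(y)^{\gamma^2/2}$ as a probability density. Under the new measure, $h_r(y)=\gamma v+n$ with $n$ centred normal of variance $v$, and $\log A=a(y)+\gamma n-\beta v$, where $a(y)$ is deterministic and does not depend on $r$.

Write $\eta_{y,r}=\eta^\perp+\Cov(\eta_{y,r},h_r(y))\,h_r(y)/v$, where $\eta^\perp$ is independent of $h_r(y)$. By Jensen's inequality, $\eta^\perp$ also satisfies the moment bound of Lemma~\ref{field}(iii). Hence the conditional expectation of $e^{p\Lambda}$ given $n$ is at most $Ce^{C|n|/v}\le C'e^{n^2/(4v)}$. The left-hand side of the claim is therefore at most
\[
C\lambda e^{-k}\int_B\dd y\int_1^\infty\dd v\int_\R\frac{e^{-n^2/(4v)}}{\sqrt{4\pi v}}\one_{\{k\le a(y)+\gamma n-\beta v<k+1\}}\,\dd n.
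\]
The inner double integral is bounded by the mean time that a Brownian motion with drift $-\beta$ spends in a unit interval. This is at most $1/\beta$.
\end{proof}

\subsection{A law of large numbers}

Define the smooth function
\[
J(z)\coloneqq\int_1^\infty\big((\phi*\phi)(z/s)-1\big)\frac{\dd s}s,
\]
and let $\eta(z)$ be the integral of $\phi((z-y)/s)-\phi(-y/s)$ against a white noise of intensity $\m$ on $\R^2\times(1,\infty)$. This is a smooth centred Gaussian field with covariance $J(z-z')-J(z)-J(z')$.

We need two classical inequalities. The von Bahr--Esseen inequality \cite{vBE} states that $\E|\sum Z_i|^q\le2\sum\E|Z_i|^q$ for independent centred variables $Z_i$. Garsia's lemma \cite[Chapter VI]{DM} concerns a continuous adapted increasing process $Z$ started from $0$. If, at every time, the conditional mean of its remaining increase is at most the conditional mean of a fixed variable $Z'\ge0$, then $\|Z_\infty\|_q\le q\|Z'\|_q$.

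\begin{proposition}\label{lln}
Let $\Phi\ge0$ be continuous on $C^1(B_{2K})$, with $\Phi(V)\le Ce^{C\Lambda}\min(A^2,A^{2\kappa})$. Then, as $\lambda\to\infty$,
\[
\frac1\lambda\int_{\W_K}\Phi(V_{y,r})\,\dd\m\to\langle\Phi\rangle\,\mu(D)\quad\text{in }L^1,\qquad\text{where}\quad\langle\Phi\rangle\coloneqq\frac1\beta\int_\R\E\big[\Phi(a+\gamma\eta+\gamma^2J)\big]e^{-a}\dd a.
\]
\end{proposition}

\begin{proof}
Since $2\kappa<1$, the constant $\langle\Phi\rangle$ is finite. By Lemma~\ref{count}, the cells with $|\log A|+\Lambda>n$ contribute an amount that tends to $0$ in $L^1$ as $n\to\infty$, uniformly in $\lambda$. Multiplying by a continuous cutoff, we may thus assume that $\Phi$ is bounded and vanishes when $|\log A|$ is large. By the same lemma, it suffices to prove the claim with $y$ restricted to a closed square $Q_0\subset D$, and with $\mu(Q_0)$ in the limit. Divide $Q_0$ into squares $Q$ of side $\delta<{\rm dist}(Q_0,\partial D)/(10K)$. The cells with $r>\delta$ contribute $O(1/\lambda)$, so we only need to consider $Z(Q)\coloneqq\int_{Q\times(0,\delta]}\Phi(V_{y,r})\dd\m$.

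We first compute the conditional mean. Fix $y\in Q_0$, and put $r=\delta e^{-u}$ and $a_\lambda\coloneqq\log(\lambda\delta^2\mu_\delta(y))$. The variable $n_u\coloneqq h_r(y)-h_\delta(y)$ has variance $u$. Its covariance with $\eta_u(z)\coloneqq(h_r-h_\delta)(y+rz)-n_u$ is
\[
J_u(z)\coloneqq\int_1^{e^u}\big((\phi*\phi)(z/s)-1\big)\frac{\dd s}s.
\]
Hence $\eta_u^\perp\coloneqq\eta_u-J_un_u/u$ is independent of $n_u$. Put $\epsilon_u(z)\coloneqq\gamma(h_\delta(y+rz)-h_\delta(y))$. After tilting by $\mu_r(y)/\mu_\delta(y)$, the variable $\log A$ has the law of $a_\lambda+S_u$. This gives $\E[Z(Q)\mid\F_\delta]=\lambda\int_Q\Theta_\lambda(y)\mu_\delta(y)\dd y$, where
\[
\Theta_\lambda(y)\coloneqq\int_\R e^{-a}\dd a\int_0^\infty\mathsf p_u(a-a_\lambda)\,\E\Big[\Phi\Big(a+\epsilon_u+\gamma\eta_u^\perp+\Big(\gamma^2+\frac{a-a_\lambda+\beta u}u\Big)J_u\Big)\,\Big|\,\F_\delta\Big]\dd u.
\]
Only a bounded range of $a$ contributes, so $\Theta_\lambda\le C$ by \eqref{green}. For $a<a_\lambda$, the same formulas show that $\beta\mathsf p_u(a-a_\lambda)\dd u$ is a probability measure, under which $\beta u/(a_\lambda-a)\to1$ in probability as $\lambda\to\infty$. As $u\to\infty$, we have $\epsilon_u\to0$ and $J_u\to J$ in $C^1$, while $\eta_u^\perp\to\eta$ in distribution in $C^1$. Hence $\Theta_\lambda(y)\to\langle\Phi\rangle$, and by dominated convergence
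\begin{equation}\label{condmean}
\lambda^{-1}\E[Z(Q_0)\mid\F_\delta]\to\langle\Phi\rangle\mu_\delta(Q_0)\quad\text{in }L^1.
\end{equation}

The same computation applies with any $s\le\delta$ in place of $\delta$. It bounds the conditional mean, given $\F_s$, of the part of $Z(Q)$ with $r\le s$ by $C\lambda\mu_s(Q)=C\lambda\E[\mu(Q)\mid\F_s]$. Garsia's lemma yields $\|Z(Q)\|_q\le C\lambda\|\mu(Q)\|_q$.

Given $\F_\delta$, the variable $Z(Q)$ depends only on the noise within distance $(2K+1)\delta$ of $Q$. The squares thus fall into a bounded number of classes, within each of which these variables are conditionally independent. By the von Bahr--Esseen inequality, and by \eqref{qmoment} for Lebesgue measure and $r=1$,
\[
\lambda^{-q}\,\E\big|Z(Q_0)-\E[Z(Q_0)\mid\F_\delta]\big|^q\le C\sum_Q\E\mu(Q)^q\le C\delta^{\varepsilon_0}.
\]
We conclude from this and \eqref{condmean} by letting first $\lambda\to\infty$ and then $\delta\to0$.
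\end{proof}

\subsection{Conditional expectations: small loops}

Let $K\ge1$, $0\le s<K$ and $V\in C(B_{2K})$. Put $\ell^V_\omega\coloneqq e^V\ell^X_\omega$, let $L^V_\omega$ be its total mass, and define a signed measure on $B_1$ by
\[
\theta^g_{s,K}(V,\cdot)\coloneqq\int_{s<\rho_\omega\le K}\E\big[g(L^V_\omega)\,\ell^V_\omega(\cdot)\big]\n(\dd\omega).
\]
Only loops meeting $B_1$ contribute, and these lie in $B_{2K}$. By Lemma~\ref{field}(i) and the scale invariance of $\m$ and $\n$, we have the following {\sl branching property}. For $(y,r)\in\W_K$, consider the part of $\E[\nu^g\mid\F_r]$ on $B(y,r)$ that comes from loops with $sr<\rho_\omega\le Kr$. Its image under $x\mapsto(x-y)/r$ is $\theta^g_{s,K}(V_{y,r},\cdot)$. The field $X$ has the same property at all of its cells.

We have $l|g(l)|\le C\|g\|_\infty\min(1,l^q)$. By \eqref{Lq}, \eqref{loops} and dominated convergence, $\theta^g_{s,K}$ therefore depends continuously on the weight $e^V$ in the uniform norm, and it extends continuously to all continuous weights $w\ge0$. Moreover,
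\begin{equation}\label{thetaq}
|\theta^g_{s,1}(V,\cdot)|(B_1)\le C\|g\|_\infty e^{C\Lambda}A^q.
\end{equation}

\begin{lemma}\label{small}
For all $V\in C^1(B_{2K})$, with constants depending on $K$,
\[
\big|\theta^g_{0,K}(V,\cdot)-c_\gamma I(g)e^{V(x)}\dd x\big|(B_1)\le C\|g\|_{C^1}e^{C\Lambda}\min(A,A^\kappa).
\]
\end{lemma}

\begin{proof}
We may assume that $\|g\|_{C^1}\le1$. By \eqref{loops}, the loops with $1<\rho_\omega\le K$ contribute at most $C\min(1,e^{C\Lambda}A)$. So we take $K=1$. In view of \eqref{thetaq}, it is enough to prove the bound $Ce^{C\Lambda}A^\kappa$.

Let $\Lambda_r$ be the supremum over $B_2$ of the gradient of $z\mapsto\gamma X_r(x+rz)$. The Cameron--Martin formula and Lemma~\ref{field}(iii) give
\begin{equation}\label{kappa1}
\E\big[(r^2\mu^X_r(x))^\kappa e^{p\Lambda_r}\big]\le C_p\,r^{\xi(\kappa)}.
\end{equation}
Conditioning on the scales above $\rho_\omega$ and using Jensen's inequality, we deduce that
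\begin{equation}\label{kappa2}
\E(L^X_\omega)^\kappa\le CM_\omega^\kappa\rho_\omega^{\xi(\kappa)},\qquad\rho_\omega\le1.
\end{equation}

\noindent{\it Step 1: freezing $V$.} For $s\in[0,1)$, consider the measure
\[
\int_{s<\rho_\omega\le1}\E\big[\ell^X_\omega(\dd x)\otimes\delta_{L^X_\omega}(\dd l)\big]\n(\dd\omega)\qquad\text{on }\R^2\times(0,\infty).
\]
It is locally finite by \eqref{Lq} and translation invariant in $x$, so it has the form $\dd x\otimes\Pi_s(\dd l)$. Put $U_s(a)\coloneqq\int g(e^al)\Pi_s(\dd l)$. For a constant function $V=a$ we then have $\theta^g_{s,1}(a,\dd x)=e^aU_s(a)\dd x$. By \eqref{thetaq} and the second formula in \eqref{loops},
\begin{equation}\label{U}
|U_s(a)|\le Ce^{(q-1)a},\qquad\text{and}\qquad\int_\R U_s(a)\dd a=\frac{I(g)}\pi\log\frac1s\quad\text{if }s>0.
\end{equation}

Let $\omega$ meet $B_1$, with $\rho_\omega\le1$, and let $x$ be a point of $\omega$. The numbers $L^V_\omega$ and $e^{V(x)}L^X_\omega$ are within a factor $e^{\Lambda\rho_\omega}$ of each other, and within a factor $e^{2\Lambda}$ of $AL^X_\omega$. Since $g$ has compact support,
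\[
\big|g(L^V_\omega)-g(e^{V(x)}L^X_\omega)\big|\,L^V_\omega\le C\Lambda\rho_\omega\,e^{2\Lambda}AL^X_\omega\,\one_{\{AL^X_\omega\le Ce^{2\Lambda}\}}\le Ce^{C\Lambda}\rho_\omega(AL^X_\omega)^\kappa.
\]
Replacing $g(L^V_\omega)$ by $g(e^{V(x)}L^X_\omega)$ turns $\theta^g_{s,1}(V,\dd x)$ into $e^{V(x)}U_s(V(x))\dd x$. Hence \eqref{kappa2} and \eqref{loops} give, uniformly in $s$,
\begin{equation}\label{freeze}
\big|\theta^g_{s,1}(V,\cdot)-e^{V(x)}U_s(V(x))\dd x\big|(B_1)\le Ce^{C\Lambda}A^\kappa\int_0^1\rho^{\xi(\kappa)-2}\dd\rho\le Ce^{C\Lambda}A^\kappa.
\end{equation}
The integral converges because $\xi(\kappa)>1$. It remains to prove that
\begin{equation}\label{rate}
|U_0(a)-c_\gamma I(g)|\le Ce^{-(1-\kappa)a},\qquad a\in\R.
\end{equation}

\noindent{\it Step 2: an approximate renewal equation.} Let $u>0$ and $r=e^{-u}$, and take $V(z)=a+\log(r^2\mu^X_r(rz))$. The branching property of $X$ on $B(0,r)$ gives
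\[
\pi r^2e^a\big(U_{sr}(a)-U_r(a)\big)=\E\,\theta^g_{s,1}(V,B_1).
\]
For each $z$, an exponential tilt shows that $\E[e^{V(z)}U_s(V(z))]=r^2e^a\,\E U_s(a+S_u)$. By \eqref{freeze} and \eqref{kappa1}, the right-hand side therefore differs from $\pi r^2e^a\,\E U_s(a+S_u)$ by at most $Ce^{\kappa a}$. Also, $l|g(l)|\le Cl^\kappa$ and \eqref{kappa2} give $|U_r(a)|\le Cr^{-2}e^{-(1-\kappa)a}$. Thus the function
\[
z_{s,u}(a)\coloneqq U_{se^{-u}}(a)-\E U_s(a+S_u)
\]
satisfies, uniformly in $s\in[0,1)$,
\begin{equation}\label{z}
|z_{s,u}(a)|\le Ce^{2u}\min\big(e^{-(1-\kappa)a},e^{(q-1)a}\big).
\end{equation}
For the second term in the minimum we used \eqref{U} and $\E e^{(q-1)S_u}=e^{-(\xi(q)-2)u}<1$. If $s>0$, then $\int z_{s,u}=uI(g)/\pi$ by \eqref{U}. By \eqref{z} and dominated convergence, this identity also holds for $s=0$.

\medskip
\noindent{\it Step 3: solving the equation.} Let $\tau_1<\tau_2<\cdots$ be the points of an independent Poisson process of rate $3$, and put $z\coloneqq\E z_{0,\tau_1}$. Then $z$ satisfies \eqref{z} without the factor $e^{2u}$, and $\int z=I(g)/(3\pi)$. We have $U_0(a)=z(a)+\E U_0(a+S_{\tau_1})$, and $\E U_0(a+S_{\tau_n})\to0$ by \eqref{U}. Iterating and using \eqref{green}, we obtain
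\[
U_0(a)=z(a)+3\int_0^\infty\E z(a+S_u)\dd u=z(a)+\frac3\beta\int_\R z(a+x)e^{-2\beta x_+/\gamma^2}\dd x.
\]
Since $(3/\beta)\int z=c_\gamma I(g)$, it follows that $|U_0(a)-c_\gamma I(g)|\le|z(a)|+(3/\beta)\int_a^\infty|z|$. This proves \eqref{rate}.
\end{proof}

\subsection{Conditional expectations: large loops}

Fix $l_0$ such that the test functions under consideration vanish on $[l_0,\infty)$. For a cell $(y,r)$ and an integer $v\ge0$, put
\[
T_v(y,r)\coloneqq\E\Big[\int_{re^v<\rho_\omega\le re^{v+1}}\one_{\{\lambda L_\omega\le l_0\}}\,\lambda\ell_\omega(B(y,r))\,\n_D(\dd\omega)\,\Big|\,\F_r\Big].
\]
This vanishes when $re^v\ge1$, because ${\rm diam}(D)\le1$.

\begin{lemma}\label{large}
On $\W_1$ we have $T_v\le C\min(1,e^\Lambda A^\kappa)$. Moreover, $\|T_v\|_\m\le C\sqrt\lambda\,e^{-\varepsilon v}$.
\end{lemma}

\begin{proof}
By \eqref{loops}, the loops in the given range of diameters that meet $B(y,r)$ have $\n$-measure at most $C$, and the integral of $o_\omega(B(y,r))/r^2$ over them equals $1$. The integrand in $T_v$ is at most $C\min(1,(\lambda\ell_\omega(B(y,r)))^\kappa)$. On $\W_1$ we have $\E[\lambda\ell_\omega(B(y,r))\mid\F_r]\le e^\Lambda A\,o_\omega(B(y,r))/r^2$. The first claim follows from Jensen's inequality and $x^\kappa\le1+x$.

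For the second claim, we apply the Cauchy--Schwarz inequality to the conditional expectation and to the integral over loops, and then integrate over cells. For a fixed loop, $r$ ranges between $\rho_\omega e^{-v-1}$ and $s\coloneqq\rho_\omega e^{-v}$. For such $r$ we have $r^{-2}\int\ell_\omega(B(y,r))^2\dd y\le C\sum_{Q\in\mathcal Q_s}\ell_\omega(Q)^2$. Therefore
\[
\|T_v\|_\m^2\le C\int\E\Xi_\omega\;\n_D(\dd\omega),\qquad\Xi_\omega\coloneqq\min\Big((\lambda L_\omega)^\kappa,\sum_{Q\in\mathcal Q_s}(\lambda\ell_\omega(Q))^q\Big),
\]
where we used the constraint $\lambda L_\omega\le l_0$ to lower the exponent $2$.

Suppose first that the cell $(x_\omega,\rho_\omega)$ belongs to $\W_1$, and let $A$ and $\Lambda$ refer to this cell. We use Jensen's inequality, and \eqref{qmoment} with $r=\rho_\omega$, $\mathcal A=\F_{\rho_\omega}$ and $w=e^\Lambda\mu_{\rho_\omega}(x_\omega)$. This gives
\[
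\E[\Xi_\omega\mid\F_{\rho_\omega}]\le C(1+M_\omega)^2e^{2\Lambda}\min(A^\kappa,e^{-\varepsilon_0v}A^q).
\]
By \eqref{loops} and Lemma~\ref{count}, these loops contribute at most
\[
C\lambda\sum_{k\in\mathbb Z}\min\big(e^{-(1-\kappa)k},e^{-\varepsilon_0v}e^{(q-1)k}\big)\le C\lambda e^{-\varepsilon v}.
\]

Along any other loop we have $d\le11\rho_\omega$, so $\|\mu_{\rho_\omega}(x)\|_q\le C\rho_\omega^{\gamma^2/2}$ by Lemma~\ref{field}(ii). Put $b_\omega\coloneqq\lambda\rho_\omega^{2+\gamma^2/2}$. The same argument with $\mathcal A$ trivial gives
\[
\E\Xi_\omega\le C(1+M_\omega)^2\min(b_\omega^\kappa,e^{-\varepsilon_0v}b_\omega^q)\le C(1+M_\omega)^2b_\omega e^{-\varepsilon v},
\]
because $\kappa<1<q$. By \eqref{loops}, these loops contribute at most $C\lambda e^{-\varepsilon v}\int_0^1\rho^{\gamma^2/2-1}\dd\rho$.
\end{proof}

\subsection{Properties of the characteristic $\chi^g$}

Put $\Upsilon^g(y,r)\coloneqq|\zeta^g_r|(B(y,r))$, so that $|\chi^g|\le C\Upsilon^g$ by Lemma~\ref{field}(i). We divide $\W_1$ into the random sets $E_0\coloneqq\{\log A<1\}$ and $E_k\coloneqq\{k\le\log A<k+1\}$, $k\ge1$. We also define the truncated characteristic
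\[
\chi^g_K(V)\coloneqq\gamma\Big(\theta^g_{0,K}(V,\phi)-c_\gamma I(g)\int\phi\,e^V\dd x\Big).
\]
It links a cell only to loops at most $K$ times as large. This corresponds to dependence on a bounded number of generations in \cite{BC}. By Lemma~\ref{small}, $(\chi^g_K)^2$ satisfies the hypotheses of Proposition~\ref{lln}.

\begin{proposition}\label{prop}
Let $g$ be a test function.
\begin{enumerate}
\item For every $K\ge1$, $\ \|\zeta^g_1(D)\|_2+\|\Upsilon^g\one_{\W_K^c}\|_\m\le C_K\|g\|_{C^1}\lambda^\kappa$.
\item There is $\varepsilon_1>0$ such that $\|\Upsilon^g\one_{E_k}\|_\m\le C\|g\|_{C^1}\sqrt\lambda\,e^{-\varepsilon_1k}$ for all $k\ge0$.
\item The limit $\sigma(g)\coloneqq\lim_{K\to\infty}\langle(\chi^g_K)^2\rangle^{1/2}$ exists and is finite. As $\lambda\to\infty$,
\[
\frac1\lambda\int(\chi^g)^2\dd\m\to\sigma(g)^2\mu(D)\quad\text{in }L^1.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
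We may assume that $\|g\|_{C^1}\le1$. The branching property and Lemma~\ref{small} give
\begin{equation}\label{basic}
\Upsilon^g\le Ce^{C\Lambda}\min(A,A^\kappa)+\sum_{v\ge0}T_v\qquad\text{on }\W_1.
\end{equation}

First, we prove (i). Take a Whitney cover of $D$ by discs $B(y_i,r_i)$ of bounded overlap, with $r_i=d(y_i)/(20K)$. By \eqref{basic} and Lemma~\ref{large}, $\Upsilon^g(y_i,r_i)\le C\log(e/r_i)e^{C\Lambda}A^\kappa$. Here $A=C\lambda r_i^{2+\gamma^2/2}e^{\gamma h_{r_i}(y_i)}$, and $h_{r_i}(y_i)$ has bounded variance. Put $b\coloneqq\xi(\kappa)$, so that $1<b<\kappa(2+\gamma^2/2)$. We obtain $\|\Upsilon^g(y_i,r_i)\|_2\le C\lambda^\kappa r_i^b$.

Let $(y,r)\in\W_K^c$. Every Whitney disc meeting $B(y,r)$ has $r_i\le r$. By \ref{A2}, at most $Cr/s$ of these discs have $r_i\in(s/2,s]$. As $(\zeta^g_r)$ is a martingale,
\[
|\zeta^g_r|(B(y_i,r_i))\le\E[\Upsilon^g(y_i,r_i)\mid\F_r].
\]
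Summing over these discs and using $b>1$, we get $\|\Upsilon^g(y,r)\|_2\le C\lambda^\kappa r^b$. The case $r=1$ bounds $\|\zeta^g_1(D)\|_2$. Since $\int_{\W_K^c}r^{2b}\dd\m<\infty$, (i) follows.

Next, we prove (ii). By Lemma~\ref{count}, the first term of \eqref{basic} has norm at most $C\sqrt\lambda\,e^{-(1/2-\kappa)k}$ on $E_k$. The same lemma gives $\|\one_{E_k}\|_\m\le C\sqrt\lambda\,e^{-k/2}$ for $k\ge1$. Hence Lemma~\ref{large} gives $\|T_v\one_{E_k}\|_\m\le C\sqrt\lambda\min(e^{-k/2},e^{-\varepsilon v})$ for all $k\ge0$. Summation over $v$ proves (ii).

Finally, we prove (iii). On $\W_K$, the branching property gives $|\chi^g-\chi^g_K(V_{y,r})|\le C\sum_{v\ge\lfloor\log K\rfloor}T_v$. By Lemma~\ref{large}, the right-hand side has norm at most $C\sqrt\lambda\,K^{-\varepsilon}$, with $C$ and $\varepsilon$ independent of $K$. Together with (i) and Proposition~\ref{lln}, this shows that
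\[
\limsup_{\lambda\to\infty}\Big\|\Big(\frac1\lambda\int(\chi^g)^2\dd\m\Big)^{1/2}-\langle(\chi^g_K)^2\rangle^{1/2}\sqrt{\mu(D)}\Big\|_2\le CK^{-\varepsilon}.
\]
Hence the numbers $\langle(\chi^g_K)^2\rangle^{1/2}$ are Cauchy as $K\to\infty$, and (iii) follows.
\end{proof}

The definition of $\sigma(g)$ does not involve $D$. Since $\chi^g$ is linear in $g$, part (iii) shows that $\sigma$ is a seminorm.

\section{A central limit theorem for smoothed traces}\label{smooth}

\begin{theorem}\label{smoothclt}
For every test function $g$, as $\lambda\to\infty$,
\[
\int_0^\infty g(t)Y_\lambda(t)\dd t\st\sigma(g^*)\sqrt{\mu(D)}\;\mathcal N,
\]
where $\mathcal N$ is a standard normal variable independent of $W$. The second moment converges to $\sigma(g^*)^2\,\E\mu(D)$.
\end{theorem}

The proof rests on the following identity, which is our counterpart of the regrouping in \cite{BC}.

\begin{lemma}\label{rep}
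For every test function $g$ and every $\lambda>0$, almost surely,
\begin{equation}\label{repeq}
\sqrt\lambda\int_0^\infty g(t)Y_\lambda(t)\dd t=\zeta^g_1(D)+\int_{D\times(0,1]}\chi^{g^*}\dd W,
\end{equation}
where the last term is an It\^o integral in the filtration $(\F_r)$.
\end{lemma}

\begin{proof}
We use the Clark--Ocone formula \cite[Section 1.3]{Nualart}. It states that a variable $Z$ in the Malliavin--Sobolev space $\mathbb D^{1,2}$ satisfies $Z=\E Z+\int\E[{\rm D}_{y,r}Z\mid\F_r]\,W(\dd y,\dd r)$.

Put $f(l)\coloneqq lg(l)$, so that $f'=g^*$. Fix a loop $\omega$ and $0<\delta<r_0<1$, and apply the formula to $Z=f(\lambda\int\mu_\delta\,\dd o_\omega)$. For $r>\delta$,
\[
{\rm D}_{y,r}Z=\gamma\,g^*\Big(\lambda\int\mu_\delta\,\dd o_\omega\Big)\,\lambda\int\phi_{y,r}\,\mu_\delta\,\dd o_\omega.
\]
Both $Z$ and this derivative are bounded by a deterministic constant. Conditioning on $\F_{r_0}$ and on $\F_1$ and letting $\delta\to0$, we get
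\[
\E[f(\lambda L_\omega)\mid\F_{r_0}]-\E[f(\lambda L_\omega)\mid\F_1]=\gamma\int_{D\times(r_0,1]}\E\big[g^*(\lambda L_\omega)\lambda\ell_\omega(\phi_{y,r})\mid\F_r\big]W(\dd y,\dd r).
\]
The loops with $\rho_\omega>s$ have finite $\n_D$-measure, so we may integrate this identity over them by the stochastic Fubini theorem.

The remaining loops change each conditional expectation given $\F_r$ by at most a constant times $\E[Z_s\mid\F_r]$, where $Z_s\coloneqq\int_{\rho_\omega\le s}(\lambda L_\omega)^q\n_D(\dd\omega)$. By \eqref{Lq}, $\E Z_s\to0$ as $s\to0$. Doob's inequality gives $\sup_r\E[Z_s\mid\F_r]\to0$ in probability. We may therefore let $s\to0$ on both sides.

By It\^o's formula, $\mu_{r_0}(D)-\mu_1(D)=\gamma\int_{D\times(r_0,1]}\mu_r(\phi_{y,r})\dd W$. Subtracting $c_\gamma I(g)\lambda$ times this identity, and using $I(g^*)=I(g)$, we find
\[
\zeta^g_{r_0}(D)=\zeta^g_1(D)+\int_{D\times(r_0,1]}\chi^{g^*}\dd W.
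\]
As $r_0\to0$, the left-hand side converges in $L^1$ to $\nu^g(D)-c_\gamma I(g)\lambda\mu(D)$. By Proposition~\ref{trace}, this is the left-hand side of \eqref{repeq}. The stochastic integral converges in $L^2$ by Proposition~\ref{prop}(i)--(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{smoothclt}]
By Proposition~\ref{prop}(i), $\lambda^{-1/2}\zeta^g_1(D)\to0$ in $L^2$. So it suffices to consider the terminal value of the continuous martingale
\[
\mathcal M_u\coloneqq\lambda^{-1/2}\int_{D\times(e^{-u},1]}\chi^{g^*}\dd W,\qquad u\ge0.
\]
By Proposition~\ref{prop}(iii), its quadratic variation $[\mathcal M]_\infty$ converges in $L^1$ to $\Sigma\coloneqq\sigma(g^*)^2\mu(D)$. This gives the second moment. For fixed $u$, the set $D\times(e^{-u},1]$ is contained in $\W_K^c$ for large $K$. Hence $[\mathcal M]_u\to0$ in $L^1$, by Proposition~\ref{prop}(i).

We conclude by the usual exponential argument; compare \cite[Section 3.2]{HH}. Stop $\mathcal M$ at the time $\tau$ at which $[\mathcal M]$ reaches $n$. For $z\in\R$, the process $\mathcal E_u\coloneqq\exp({\rm i}z\mathcal M_{u\wedge\tau}+z^2[\mathcal M]_{u\wedge\tau}/2)$ is a martingale, bounded uniformly in $\lambda$. If $Z$ is integrable and $\F_{e^{-u}}$-measurable, then $\E[Z\mathcal E_\infty]=\E[Z\mathcal E_u]\to\E Z$. By approximation, this holds for every integrable $Z$. For bounded $Z$ it follows that
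\[
\E\big[Ze^{{\rm i}z\mathcal M_\tau}\big]=\E\big[Z\mathcal E_\infty e^{-z^2([\mathcal M]_\infty\wedge n)/2}\big]\to\E\big[Ze^{-z^2(\Sigma\wedge n)/2}\big].
\]
Since $\mathbb P(\tau<\infty)\le\E[\mathcal M]_\infty/n$, letting $n\to\infty$ proves the stable convergence.
\end{proof}

\section{Proof of our main result}\label{proofmain}

Throughout this section, $g_\circ\ge0$ is a fixed test function supported in $[1/8,1/4]$ with $\int g_\circ=1$. Thus $\hat g_\circ(y)\ge e^{-y/4}$ for $y\ge0$.

\subsection{Removing the smoothing}

\begin{proposition}\label{tight}
For every integer $j\ge0$, the $j$-th derivative of $Y_\lambda$ satisfies $\sup_{\lambda\ge1}\|Y_\lambda^{(j)}(1)\|_2<\infty$.
\end{proposition}

\begin{proof}
Let $n$ be a large integer, to be chosen below. Take $\psi\in C_c^\infty(-1/2,1/2)$ with integral $1$ and vanishing moments of orders $1,\dots,n$. For $\delta\in(0,1]$, put
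\[
g_\delta(t)\coloneqq(-\partial_t)^j\big[\delta^{-1}\psi((t-1)/\delta)\big].
\]
Then $\|g_\delta\|_{C^1}+\|g_\delta^*\|_{C^1}\le C\delta^{-j-3}$, and $\int g_\delta Y_\lambda\to Y_\lambda^{(j)}(1)$ almost surely as $\delta\to0$. By Fatou's lemma and Lemma~\ref{rep}, it suffices to show that
\begin{equation}\label{goal}
\|\zeta^g_1(D)\|_2+\|\Upsilon^{g^*}\|_\m\le C\sqrt\lambda\qquad\text{for }g=g_{\delta'},\ \text{uniformly in }\delta'\in(0,1]\text{ and }\lambda\ge1.
\end{equation}

We have $\hat g_\delta(y)=(-y)^je^{-y}\int\psi(s)e^{-\delta ys}\dd s$. Let $\delta'\le\delta\le1$ and $f\coloneqq g_{\delta'}-g_\delta$. Taylor's formula and the vanishing moments give
\[
|\hat f(y)|+|\widehat{f^*}(y)|\le C\delta^ne^{-y/4}\le C\delta^n\hat g_\circ(y),\qquad y\ge0.
\]
Hence $|I(f)|=|I(f^*)|\le C\delta^n$, and Proposition~\ref{trace} gives the inequality of measures $|\nu^f|+|\nu^{f^*}|\le C\delta^n\nu^{g_\circ}$. Taking conditional expectations,
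\begin{equation}\label{dom}
|\zeta^f_r|+|\zeta^{f^*}_r|\le C\delta^n\big(|\zeta^{g_\circ}_r|+\lambda\mu_r\big).
\end{equation}
Lemma~\ref{count} gives $\|\lambda\mu_r(B(y,r))\one_{E_k}\|_\m\le C\sqrt\lambda\,e^{k/2}$ for $k\ge0$. For $(y,r)\in\W_1^c$, Lemma~\ref{field}(ii) gives $\|\mu_r(B(y,r))\|_2\le Cr^2$. Thus $\|\mu_1(D)\|_2$ and $\|\mu_r(B(y,r))\one_{\W_1^c}\|_\m$ are finite.

Now write $g=g_\delta+f$. Apply Proposition~\ref{prop} to the first term, and \eqref{dom} together with Proposition~\ref{prop} for $g_\circ$ to the second. This gives
\begin{align*}
\|\Upsilon^{g^*}\one_{E_k}\|_\m&\le C\sqrt\lambda\,\big(\delta^{-j-3}e^{-\varepsilon_1k}+\delta^ne^{k/2}\big),\\
\|\zeta^g_1(D)\|_2+\|\Upsilon^{g^*}\one_{\W_1^c}\|_\m&\le C\big(\delta^{-j-3}\lambda^\kappa+\delta^n\lambda\big).
\end{align*}
Both bounds also hold for $\delta<\delta'$, directly by Proposition~\ref{prop}. We choose $\delta=e^{-\varepsilon_1k/(2j+6)}$ in the first and $\delta=\lambda^{-(1/2-\kappa)/(j+3)}$ in the second. If $n$ is large enough, the first is at most $C\sqrt\lambda\,e^{-\varepsilon_1k/2}$ and the second is at most $C\sqrt\lambda$. Summing over $k$ proves \eqref{goal}.
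\end{proof}

\subsection{Positivity of the variance}

\begin{proposition}\label{positive}
There is a test function $g$ with $\sigma(g^*)>0$.
\end{proposition}

\begin{proof}
Put $\tilde g(t)\coloneqq g_\circ(t/4)/4$. Then $\nu^{\tilde g}_\lambda=\nu^{g_\circ}_{\lambda/4}$ and $I(\tilde g)=I(g_\circ)/4$, so $\sigma(\tilde g)=\sigma(g_\circ)/2$ by Proposition~\ref{prop}(iii). The function $g_\circ-\tilde g$ has integral zero. It therefore equals $g^*$ for the test function $g(t)\coloneqq t^{-1}\int_0^t(g_\circ-\tilde g)$, and $\sigma(g^*)\ge\sigma(g_\circ)/2$. It remains to show that $\sigma(g_\circ)>0$.

Since $g_\circ$ and $\phi$ are non-negative, $\chi^{g_\circ}\ge\chi^{g_\circ}_K(V_{y,r})$ on $\W_K$. Propositions~\ref{lln} and~\ref{prop}(iii) then give
\begin{equation}\label{lower}
\sigma(g_\circ)^2\ge\big\langle(\chi^{g_\circ}_K)_+^2\big\rangle\qquad\text{for every }K\ge1.
\end{equation}

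We next find $K$ and $V\in C(B_{2K})$ with $\chi^{g_\circ}_K(V)>0$. Let $w_0\ge0$ be continuous, not identically zero, and supported in $\{\phi\ge\phi(0)/2\}$. Then $p_0\coloneqq\mathbb P(\mu^X(w_0)>0)>0$. We first use the weight $w=\delta w_0$ in place of $e^V$. For $K>2$, let $D_K$ be the open disc of radius $K/2$ about the origin. Let $1/\lambda_1'$ be the top eigenvalue of its Green operator on $L^2(w\mu^X)$. Keeping only the loops in $D_K$ and applying Proposition~\ref{trace}, we see that
\[
\theta^{g_\circ}_{0,K}(\log w,\phi)\ge\frac{\phi(0)}2\,\E\big[e^{-\lambda_1'/4}\one_{\{\mu^X(w)>0\}}\big].
\]
Testing the Green operator on constant functions gives $1/\lambda_1'\ge\pi^{-1}\mu^X(w)\inf_{B_1\times B_1}G_{D_K}$, and the infimum tends to infinity with $K$. The lower bound above therefore tends to $\phi(0)p_0/2$ as $K\to\infty$, whatever the value of $\delta>0$. Choose $\delta$ so that $c_\gamma I(g_\circ)\int\phi w<\phi(0)p_0/2$, and then choose $K$ large. By continuity in the weight, $V=\log(w+\delta')$ satisfies $\chi^{g_\circ}_K(V)>0$ for small $\delta'>0$.

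Thus $\{\chi^{g_\circ}_K>0\}$ is a non-empty open subset of $C(B_{2K})$. By \eqref{lower} and the definition of $\langle\cdot\rangle$, it is enough to check that $\eta$ has full support in $\{V\in C(B_{2K}):V(0)=0\}$. The support of a centred Gaussian measure is a closed subspace. If it were a proper subspace, then by the Hahn--Banach theorem there would be a non-zero signed measure $\upsilon$ on $B_{2K}$, of total mass zero, with
\[
0=\Var\,\upsilon(\eta)=\int_1^\infty\int_{\R^2}\Big(\int\phi((z-y)/s)\,\upsilon(\dd z)\Big)^2s^{-3}\dd y\,\dd s.
\]
The Fourier transform of $\upsilon$ would then vanish near the origin. As it is entire, this forces $\upsilon=0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

\begin{proof}
We have $Y_\lambda(ts)=t^{-1/2}Y_{\lambda/t}(s)$, and so $Y_\lambda^{(j)}(t)=t^{-j-1/2}Y_{\lambda/t}^{(j)}(1)$. By Proposition~\ref{tight}, $\E\int(Y_\lambda^2+(Y_\lambda')^2)\dd t$ stays bounded as $\lambda\to\infty$, when the integral is taken over any compact interval of $(0,\infty)$. The Sobolev embedding shows that $(Y_\lambda)$ is tight in $C(0,\infty)$. Hence so is $(Y_\lambda/\sqrt{\mu(D)})$, also after conditioning on any event of positive probability.

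Let $\mathcal G$ be a subsequential limit of the latter family under such a conditioning. By Theorem~\ref{smoothclt}, $\int g\,\mathcal G$ is centred normal with variance $\sigma(g^*)^2$ for every test function $g$. This determines the law of $\mathcal G$. That law is centred Gaussian and depends neither on the subsequence, nor on the event, nor on $D$. It does not depend on $\phi$ either, since the law of $(Y_\lambda,\mu(D))$ does not. This proves the stable convergence.

Put $\sigma_\gamma^2\coloneqq\Var\mathcal G(1)$. The scaling relation gives $\Var\mathcal G(t)=\sigma_\gamma^2/t$. If $\sigma_\gamma$ were zero, then $\mathcal G$ would vanish identically, contradicting Proposition~\ref{positive}.

The first statement in \eqref{clt} is the convergence of $Y_\lambda(1)$ with $\lambda=1/t$. For the second, let $g_\delta\ge0$ be test functions with integral $1$ and support in $[1-\delta,1+\delta]$. The bound on $Y_\lambda'$ gives $\|Y_\lambda(1)-\int g_\delta Y_\lambda\|_2\le C\delta$ for $\delta\le1/2$ and $\lambda\ge2$. By Theorem~\ref{smoothcl t}, $\|\int g_\delta Y_\lambda\|_2^2\to\sigma(g_\delta^*)^2\,\E\mu(D)$. Finally, $\sigma(g_\delta^*)\to\sigma_\gamma$ as $\delta\to0$, because the Gaussian variables $\int g_\delta\,\mathcal G$ converge almost surely to $\mathcal G(1)$.
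\end{proof}

\begin{appendices}
\section{Proof of Lemmas~\ref{field} and~\ref{moments}}\label{appA}

\begin{proof}[Proof of Lemma~\ref{field}]
The Fourier transform of $\phi$ is $F(|\cdot|)$. Plancherel's formula gives $\int_0^\infty F(s)^2s\,\dd s=2\pi$, and hence $\int_0^\infty F(r\sqrt{-\Delta_D})^2r\,\dd r=2\pi(-\Delta_D)^{-1}$. This says that $\int\phi_{y,r}(x)\phi_{y,r}(x')\dd\m=G_D(x,x')$, where the integral is over $D\times(0,\infty)$. The first assertion follows. The rapid decay of $F$ and elliptic regularity show that the kernels and the fields $h_r$ are smooth in $D$.

We prove (i). The operator $F(r\sqrt{-\Delta_D})$ is a mixture of the wave operators $\cos(t\sqrt{-\Delta_D})$ with $|t|\le r$. These have propagation speed at most one \cite{Sikora}, which gives the claim about the support. If the initial datum is supported in $\{d>r\}$, then the free wave does not reach $\partial D$ by time $r$, so it coincides with the Dirichlet wave. As the kernel is symmetric, this gives the formula for $\phi_{y,r}$. Finally, $|F(s)|\le C(1+s^2)^{-2}$. By domination of heat kernels, the kernel of $(1-r^2\Delta_D)^{-2}$ is at most $Cr^{-2}$ on the diagonal. The eigenfunction expansion and the Cauchy--Schwarz inequality yield $|\phi_{y,r}|\le C$.

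Next, we prove (ii). The function $\phi*\phi$ is radial, compactly supported and equal to $1$ at the origin. A change of variables shows that
\[
\int_0^\infty\big((\phi*\phi)(z/s)-\one_{\{s>1\}}\big)\frac{\dd s}s=a_0-\log|z|
\]
for some constant $a_0$. Put $G^{\rm reg}(x,x')\coloneqq G_D(x,x')+\log|x-x'|$, so that $G^{\rm reg}(x,x)=\log R(x)$. Subtracting the scales below $r$ from $G_D$ and using (i), we get
\begin{equation}\label{cov}
\Cov(h_r(x),h_r(x'))=G^{\rm reg}(x,x')-\log r-a_0+J((x-x')/r)\qquad\text{if }d(x),d(x')\ge r.
\end{equation}
This gives the first formula in (ii). In particular $\Var h_{d(x)}(x)\le\log4-a_0$, while each scale $s<d(x)$ contributes variance $\dd s/s$. The two inequalities follow.

Finally, we prove (iii). On $B(y,d(y)/2)^2$, the function $G^{\rm reg}-\log(d(y)/2)$ is harmonic in each variable, and it is non-negative by the maximum principle. Its value at $(y,y)$ is at most $\log8$. By Harnack's inequality, it is bounded on $B(y,d(y)/3)^2$, so its derivatives of order $j$ are $O(d(y)^{-j})$ on $B(y,d(y)/4)^2$. By \eqref{cov}, both the covariance of $\eta_{y,r}$ and the function $\Cov(\eta_{y,r}(\cdot),h_r(y))$ have derivatives of every order bounded uniformly on $B_{2K}$. The Sobolev embedding and Gaussian concentration give the exponential moments. For $X$, the same derivative bounds follow from $\Cov(X_r(x),X_r(x'))=\int_r^1(\phi*\phi)((x-x')/s)\dd s/s$.
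\end{proof}

\begin{proof}[Proof of Lemma~\ref{moments}]
We begin with (i). Let $\mathsf b$ be a Brownian bridge of duration $1$. A loop of duration $u$ has diameter $\rho=\sqrt u\,\rho_{\mathsf b}$, and $M_\omega$ is invariant under scaling. The substitution $u=\rho^2/\rho_{\mathsf b}^2$ turns $(2\pi u^2)^{-1}\dd u$ into $\pi^{-1}\rho_{\mathsf b}^2\rho^{-3}\dd\rho$. Multiplying by the duration $u$ gives $\pi^{-1}\dd\rho/\rho$. This proves the second formula in \eqref{loops}, by translation invariance.

For the first formula, we need $\E[\rho_{\mathsf b}^2(1+M_{\mathsf b})^2]<\infty$. The diameter $\rho_{\mathsf b}$ has all positive and negative moments. Each half of $\mathsf b$, read from the origin, has a bounded density with respect to Brownian motion. From any starting point, the mean time that Brownian motion spends in a square of side $s\le1$ before time $1$ is at most $Cs^2\log(e/s)$. The Markov property therefore gives, for every integer $p\ge1$,
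\[
\E\sum_{Q\in\mathcal Q_s}o_{\mathsf b}(Q)^p\le C_p\big(s^2\log(e/s)\big)^{p-1}.
\]
We divide by $s^{\vartheta p}$ and sum over dyadic $s$, with $p$ large. This shows that the supremum of $o_{\mathsf b}(Q)s^{-\vartheta}$, over all squares $Q$ of any side $s$, has all moments. Hence so does $M_{\mathsf b}$.

For (ii) we use the standard argument for branching random walk martingales; compare \cite{Biggins}. All expectations in this paragraph are conditional on $\mathcal A$. Put $s_n\coloneqq s2^{-n}$ and $Z_n(B)\coloneqq\int_B\mu_{s_n}\dd o$. Jensen's inequality and Lemma~\ref{field}(ii) give
\[
\E Z_n(B)^q\le Cw^q(r/s_n)^{\gamma^2q(q-1)/2}o(B)^q.
\]
Partition $Q$ into squares $Q'$ of side $s_n$. Given $\F_{s_n}$, the variables $Z_{n+1}(Q')-Z_n(Q')$ are centred, and by Lemma~\ref{field}(i) they split into nine classes of independent variables. The von Bahr--Esseen inequality gives
\[
\E|Z_{n+1}(Q)-Z_n(Q)|^q\le Cw^q(r/s_n)^{\gamma^2q(q-1)/2}\sum_{Q'}o(Q')^q\le Cw^q(Mr^2)^{q-1}(s_n/r)^{\varepsilon_0}o(Q).
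\]
The same bound with $n=0$ holds for $\E Z_0(Q)^q$. Minkowski's inequality and Doob's maximal inequality prove \eqref{qmoment}.
\end{proof}

\section{The trace formula}\label{appB}

\begin{proof}[Proof of Proposition~\ref{trace}]
Write $\mathsf g\coloneqq G_D/\pi$ for the Green function of Brownian motion killed on $\partial D$. We use the moment formula for the loop measure, which follows from the Markov property; see \cite{LeJan}. For $n\ge2$ and measurable $\psi_1,\dots,\psi_n\ge0$,
\begin{equation}\label{kac}
\int\prod_{i=1}^no_\omega(\psi_i)\,\n_D(\dd\omega)=\sum_\varsigma\int_{D^n}\prod_{i=1}^n\mathsf g(x_i,x_{\varsigma(i)})\,\psi_i(x_i)\,\dd x_i,
\end{equation}
where $\varsigma$ runs over the $(n-1)!$ cyclic permutations of $\{1,\dots,n\}$.

By \eqref{qmoment}, $\E\sum_{Q\in\mathcal Q_s}\sup_{r\le1}\mu_r(Q)^q\le Cs^{\varepsilon_0}$. By the Borel--Cantelli lemma, there is almost surely a finite constant $C'$ such that $\mu_r(B(x,s))\le C's^{\varepsilon_0/(2q)}$ for all $x$ and all $r,s\le1$. The same bound then holds for $\mu$. Since $\mathsf g$ has only a logarithmic singularity, $\sup_{r,x}\int\mathsf g(x,x')^p\mu_r(\dd x')<\infty$ for every $p$.

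By H\"older's inequality, the cyclic products in \eqref{kac} are thus bounded in $L^2(\mu_{r_1}\otimes\dots\otimes\mu_{r_n})$, uniformly in $r_1,\dots,r_n$. They are continuous off the diagonals, which are $\mu^{\otimes n}$-null. Hence, for non-negative $\psi_i\in C(\overline D)$, the right-hand side of \eqref{kac} with $\psi_i\mu_{r_i}$ in place of $\psi_i$ converges as $r_1,\dots,r_n\to0$. Its limit is the same expression with $\psi_i\,\dd\mu$.

Expanding even powers of differences, we see that $\omega\mapsto o_\omega(\psi\mu_r)$ is Cauchy in $L^p(\n_D)$ as $r\to0$ for every even $p$, and hence for every $p\ge2$. By Fubini's theorem, its limit is $\ell_\omega(\psi)$. Therefore, for $\psi\in C(\overline D)$ with $\psi\ge0$ and for $n\ge1$,
\[
\int\ell_\omega(\psi)L_\omega^n\,\n_D(\dd\omega)=n!\,{\rm Tr}(\psi\,\mathbf G^{n+1})=\int_0^\infty t^n\sum_je^{-\lambda_jt}\mu(\psi e_j^2)\,\dd t.
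\]
So the finite measures $\int\ell_\omega(\psi)L_\omega\,\delta_{L_\omega}(\dd t)\,\n_D(\dd\omega)$ and $t\sum_je^{-\lambda_jt}\mu(\psi e_j^2)\dd t$ on $(0,\infty)$ have the same moments. The second has an exponential moment, so they coincide. Integrating $\lambda g(\lambda t)/t$ against both proves the formula.

The argument applies unchanged to $w\mu^X$ on a disc, with the sum running over the non-zero eigenvalues of the Green operator.
\end{proof}
\end{appendices}

\end{document}
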